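\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\P{{\bf P}}
\def\A{{\bf A}}
\def\F{{\bf F}}
\def\phi{{\varphi}}
\def\eps{\varepsilon}
\def\lra{\longrightarrow}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[lemm]{Remark}

\begin{document}
\title[Threefolds with trivial third cohomology]{On the stable birational types of threefolds with trivial third cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study unirational complex threefolds $X$ with $H^3(X,\Z)=0$. Although they have no periods, we prove that their stable birational types depend on arbitrarily many moduli: for each $m$, we give an explicit $m$-parameter family that meets every stable birational class in a countable set. The same holds for their Chow motives, so that motives with zero integral cohomology also have arbitrarily many moduli. We show moreover that a stably rational threefold with $H^3=0$ can deform to one with no Chow decomposition of the diagonal, and that the very general conic bundles of Sarkisov, whose discriminant is a plane curve of geometric genus 1, are not stably rational.
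\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent{\bf Variation of the stable birational type.} Given a family of rationally connected varieties, which of its members are stably birational? This problem was raised by Shinder, who proved that two very general hypersurfaces of the same degree and dimension are not stably birational as soon as one smooth such hypersurface is not stably rational (\cite{sh}; see also \cite{sc2}). Voisin recently showed that a very general cubic threefold, quartic threefold, or sextic double solid is stably birational to no other smooth member of its family (\cite{v4}). Her proof goes through the period map: it uses the absence of a cohomological decomposition of the diagonal to produce an isogeny between intermediate Jacobians.

We consider here rationally connected threefolds $X$ with $H^3(X,\Z)=0$. Their cohomology is torsion-free and algebraic, they have a cohomological decomposition of the diagonal, and they have no periods. The integral Chow motive of $X$ is the sum of Lefschetz motives and of a motive $N(X)$ with zero cohomology (\S\ref{mot}). Ottem proved, by reduction to characteristic 2, that $N(X)$ is nonzero for the desingularization of a certain 10-nodal quartic double solid, which is therefore not stably rational (\cite{o}). This leaves open how $N(X)$, and the stable birational type of $X$, behave under deformation.

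\smallskip
\noindent{\bf Maximal variation without periods.} For $m\ge 1$ and $c\in\C^m$, the equation
\begin{equation}\label{eqx}
s^2-yt^2=x(x-1)\bigl((y^{m+1}+1)x-y^{m+1}-c_my^m-\dots-c_1y\bigr)
\end{equation}
defines a unirational threefold, which has a smooth projective model $X_c$ with $H^3(X_c,\Z)=0$ (Proposition \ref{hx}). Our main result (Theorem \ref{main}) holds for {\em every} $c$: if $X_c$ is stably birational to a smooth projective variety $Y$ defined over an algebraically closed field $k\subset\C$, or if $N(X_c)$ is a summand of the motive of $Y$, then $c\in k^m$. Thus {\em each stable birational class contains $X_c$ for at most countably many $c$,} and {\em Chow motives with zero integral cohomology depend on arbitrarily many parameters.}

Furthermore, $X_c$ can be stably rational only if all the $c_i$ are integral over $\Z[\frac12]$, and the members of the family which are defined over $\Q$ already lie in infinitely many stable birational classes (Corollary \ref{arith}).

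\smallskip
\noindent{\bf Zero-cycles over valued fields.} Our threefolds are conic bundles over the $(x,y)$-plane. When the ground field has a nonarchimedean absolute value, a generic point of $\R^2$ defines a completion $F$ of the field of rational functions in $x$ and $y$, over which the conic may or may not split. Suppose that a polygon contains a split point and is surrounded by nonsplit points. We prove (Theorem \ref{crit}) that counting the points of a zero-cycle that lie over the polygon, with suitable weights, gives a homomorphism $\CH_0(X_F)\to\Z/2\Z$ which is nonzero in degree 0.

This is an analog of the obstruction given by a disconnected real locus. The weights are the values of the symbol $(x,y)$, which also underlies the unramified classes of \cite{co}, \cite{hpt}, and \cite{sc1}; tropical methods were brought to the stable rationality problem, in a different way, in \cite{no}. The new point is that {\em nothing is required at the corners of the polygon.} This is why the obstruction can be nonzero on threefolds whose diagonal decomposes in cohomology.

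\smallskip
\noindent{\bf Two other families.} We construct in \S\ref{fam} a smooth family of threefolds with $H^3=0$ in which some fibers are stably rational and have a motive of Lefschetz type, whereas the very general fiber has no Chow decomposition of the diagonal. That stable rationality is not deformation invariant in dimension 3 is due to Hassett, Kresch, and Tschinkel (\cite{hkt2}); we see here that this happens even when there is no intermediate Jacobian.

In \S\ref{sark}, we treat conic bundles whose discriminant is a nodal plane curve of degree $d$ and geometric genus 1. For $d\ge12$, these are Sarkisov's irrational threefolds with $H^3=0$ (\cite{sa}), and Ottem's example is a special one with $d=6$. We prove that {\em the very general one is not stably rational for every $d\ge 6$,} which is the optimal range. The case of smooth discriminants is in \cite{hkt1}.

Our method does not decide whether the stable birational classes meet the family (\ref{eqx}) in finite sets, and it says nothing about the stable rationality of $X_c$ when $c$ is integral over $\Z[\frac12]$.

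\section{Notation}

$\bullet$ Varieties are defined over fields of characteristic 0. If $X$ is smooth and projective over $K$ and $F$ is an extension of $K$, we let $A_0(X_F)\subset\CH_0(X_F)$ be the subgroup of classes of degree 0. Both groups are stable birational invariants of $X$. When $K$ is algebraically closed, $X$ has a Chow decomposition of the diagonal if and only if $A_0(X_F)=0$ for all $F$, and this property is unchanged if we replace $K$ with a larger algebraically closed field.

$\bullet$ A {\em valued field} $F$ is a field with a nonarchimedean absolute value. We write $\lambda=\log|\cdot|$ and $\Gamma_F=\lambda(F^*)\subset\R$. An absolute value on $F$ extends to any field extension of $F$.

$\bullet$ A valued field $K$ is {\em admissible} if it is algebraically closed of characteristic 0, if $|2|=1$, and if $\Gamma_K$ is countable. We then write $\Gamma=\Gamma_K$; this is a $\Q$-vector space.

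$\bullet$ For $a,b\in K(x,y)^*$, a {\em model} of $(a,b)$ is a smooth projective threefold $X$ with a morphism $(x,y):X\to\P^1\times\P^1$ whose generic fiber is the conic $s^2=at^2+bu^2$. We also write $(a,b)$ for the corresponding Brauer class.

$\bullet$ A {\em polygon} is a finite union of compact convex polygons in $\R^2$.

\section{The homomorphism $\phi_P$}

We fix an admissible field $K$, elements $a$ and $b$ of $K(x,y)^*$, and a model $X$ of $(a,b)$.

\subsection{Split and nonsplit points}
A point $r=(r_1,r_2)$ of $\R^2$ is {\em generic} if $r_1$ and $r_2$ are linearly independent in the $\Q$-vector space $\R/\Gamma$. Generic points are dense. For such an $r$, there is a unique extension of the absolute value to $K(x,y)$ with $\lambda(x)=r_1$ and $\lambda(y)=r_2$, namely
$$\lambda\Bigl(\sum a_{ij}x^iy^j\Bigr)=\max\,(\lambda(a_{ij})+ir_1+jr_2).$$
Let $H_r$ be the completion. It has the same residue field as $K$, and its value group is $\Gamma\oplus\Z r_1\oplus\Z r_2$. If $\lambda(h)\in\Gamma+ir_1+jr_2$, we say that $(i,j)$ is the {\em exponent} of $h$ at $r$. By Hensel's lemma, $h$ is a square in $H_r$ if and only if its exponent is in $2\Z^2$.

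We say that $r$ is {\em split} if the conic $s^2=at^2+bu^2$ has a point over $H_r$.

\begin{lemm}\label{split}
A generic point $r$ is nonsplit if and only if the exponents of $a$ and $b$ at $r$ are linearly independent modulo $2$. When $a=y$, this means that the first coordinate of the exponent of $b$ is odd.
\end{lemm}

\begin{proof}
If the exponents are independent, the nonzero terms among $s^2$, $at^2$, and $bu^2$ have distinct absolute values, and the conic has no points. Otherwise, one of $a$, $b$, or $-ab$ is a square, and it has a point.
\end{proof}

\subsection{Isolated polygons}\label{isol}
We say that a polygon $P$ is {\em isolated} if every point of $\partial P$ {\em which is not in $\Gamma^2$} has a neighborhood in which all generic points outside of $P$ are nonsplit.

Fix a generic point $r$ and set $F=H_r$. Let $\overline F$ be an algebraic closure of $F$ and let $\F$ be its completion. We have $\Gamma_\F=\Gamma\oplus\Q r_1\oplus\Q r_2$. For $\gamma\in\Gamma_\F$, we write $\bar\gamma\in\Q^2$ for its class modulo $\Gamma$.

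If $z\in X(\overline F)$ is a point where $x$ and $y$ are finite and nonzero, we set
$$\tau(z)=\bigl(\lambda(x(z)),\lambda(y(z))\bigr)\in\R^2,\qquad
\omega(z)=\det\bigl(\bar\lambda(x(z)),\bar\lambda(y(z))\bigr)\in\Q.$$
Given a polygon $P$ and a zero-cycle $Z$ on $X_F$, which we write as $\sum n_zz$ over $\overline F$, we set
$$\phi_P(Z)=\sum_{\tau(z)\in P}n_z\,\omega(z),$$
where points at which $\tau$ is not defined are omitted. This is an integer. Indeed, by Ostrowski's lemma, we have for any finite extension $F'$ of $F$
\begin{equation}\label{ostr}
[\bar\lambda(F'^*):\Z^2]\ \hbox{ divides }\ [F':F].
\end{equation}

\begin{theo}\label{crit}
If $P$ is isolated, $\phi_P$ induces a homomorphism
$$\CH_0(X_F)\lra\Z/2\Z.$$
If moreover $r$ is split and belongs to $P$, this homomorphism is nonzero on $A_0(X_F)$.
\end{theo}

The second assertion follows from the first. If $r$ is split, there is a point $p\in X(F)$ over the tautological point $(x,y)$, and $\phi_P(p)=1$. On the other hand, $\phi_P$ vanishes on $X(K)$.

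For the first assertion, let $C$ be the normalization of an integral curve in $X_F$ and let $g\in F(C)^*$. We must show that $\phi_P(\Div(g))$ is even. If $C$ maps into a curve of $\P^1\times\P^1$ defined over $K$, then, at each point $z$ of $C$ where $\tau$ is defined, two terms of the equation of this curve have the same absolute value, so that $\omega(z)=0$. We may therefore assume that $K(x,y)$ embeds into $F(C)$. In that case, {\em the conic $s^2=at^2+bu^2$ has a point over $F(C)$.} The proof is completed in the next two subsections.

\subsection{The flow $\rho$}\label{flow}
Let $D\subset C(\overline F)$ be a finite set, stable under $G=\Gal(\overline F/F)$, which contains the zeroes and poles of $x$, $y$, and $g$, and at least three points of each component of $C_\F$. We use the structure theory of the Berkovich curve $C_\F^{\rm an}$ (\cite{bpr}, \S\S3--5, in particular Theorems 4.22 and 5.15).

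The pair $(C_\F,D)$ has a canonical skeleton $\Sigma$. This is a finite metric graph whose bounded edges have lengths in $\Gamma_\F$, with one infinite ray for each point of $D$. A point $\xi\in\Sigma$ is an absolute value on the function field of a component of $C_\F$, and we write $\lambda_\xi$ for its logarithm. If $\xi$ is a vertex, its value group is $\Gamma_\F$. If $\xi$ lies on an edge, at distance $\ell\notin\Gamma_\F$ from a vertex, its value group is $\Gamma_\F\oplus\Z\ell$ and its residue field is that of $\F$, hence that of $K$. For $h\in\{x,y,g\}$, the function $\xi\mapsto\lambda_\xi(h)$ has the following properties:
\begin{itemize}
\item it is affine on each oriented edge $e$, with integral slope $s_e(h)$;
\item at each vertex, its outgoing slopes add up to 0;
\item its slope on the ray that goes to $z\in D$ is $-\ord_z(h)$.
\end{itemize}
The group $G$ acts on $\Sigma$ and leaves these three functions invariant.

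For an oriented edge $e$ with origin $v$, we set
$$A_e(h)=\bigl(\bar\lambda_v(h),s_e(h)\bigr)\in\Q^2\oplus\Z,\qquad
\rho(e)=\det\bigl(A_e(x),A_e(y),A_e(g)\bigr).$$
Replacing $v$ with the other end of $e$ adds multiples of the third coordinate to the first two. Therefore, $\rho$ changes sign when the orientation is reversed. By linearity in the third coordinate, {\em the sum of the $\rho(e)$ over the edges that leave a given vertex is $0$.} If $e$ is the ray that goes to a point $z$ where $\tau$ is defined, we have $s_e(x)=s_e(y)=0$, hence
$$\rho(e)=-\ord_z(g)\,\omega(z).$$

Let $\tau:\Sigma\to\R^2$ be the map $\xi\mapsto(\lambda_\xi(x),\lambda_\xi(y))$. It is constant, equal to $\tau(z)$, on the rays just considered, and it is unbounded on the other rays. An {\em exit} is a germ of an oriented segment of $\Sigma$ whose origin is in $\tau^{-1}(P)$ and whose other points are not. There are finitely many exits, and each inherits a value of $\rho$ from the oriented edge that contains it.

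Subdivide $\Sigma$ at the origins of the exits and add up the relations $\sum\rho(e)=0$ at all vertices in $\tau^{-1}(P)$. The bounded edges contained in $\tau^{-1}(P)$ cancel out, and we obtain
\begin{equation}\label{sum}
\phi_P(\Div(g))=\sum_{e\ {\rm exit}}\rho(e).
\end{equation}

\subsection{The contribution of an exit}
The group $G$ permutes the exits and preserves $\rho$. In view of (\ref{sum}), Theorem \ref{crit} results from the following lemma, where $\Z_{(2)}$ is the ring of rationals with odd denominator.

\begin{lemm}
If the $G$-orbit of an exit $e$ has $n$ elements, then $n\rho(e)\in2\Z_{(2)}$.
\end{lemm}

\begin{proof}
We may assume $\rho(e)\ne0$, so that $A_e(x)$ and $A_e(y)$ are linearly independent. The image by $\tau$ of the origin of $e$ is a point of $\partial P$. It is not in $\Gamma^2$. Indeed, $\tau$ is not constant on $e$; if it took a value in $\Gamma^2$, at distance $\ell$ from $v$, we would have $\ell\in\Gamma_\F$, and $A_e(x)$ and $A_e(y)$ would both be multiples of $(-\bar\ell,1)$.

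Choose a point $\xi$ on $e$, close to its origin, at distance $\ell\notin\Gamma_\F$ from $v$. For any nonzero rational function $h$ on the corresponding component of $C_\F$, let
$$A(h)\in(\Gamma_\F\oplus\Z\ell)/\Gamma=\Q^2\oplus\Z$$
be the class of $\lambda_\xi(h)$. For $h\in\{x,y,g\}$, this is $A_e(h)$. In particular, $\tau(\xi)$ is generic. Since $P$ is isolated, $\tau(\xi)$ is nonsplit.

Let $F'$ be the fixed field of the stabilizer of $e$; it has degree $n$ over $F$. The group $\Gal(\overline F/F')$ fixes $\xi$, because $\tau$ is invariant and is injective on $e$. Let $L$ be the compositum of $F'$ and $F(C)$ in the function field of the component, and set
$$\Lambda=A(L^*),\qquad\Lambda_0=\Lambda\cap\Q^2,\qquad\Lambda'=\bar\lambda(F'^*)\subset\Lambda_0.$$

{\em The torsion group $\Lambda_0/\Lambda'$ has no elements of order $2$.} Let $h\in L^*$ be such that $2A(h)\in\Lambda'$. There exists $\beta\in F'$ with $|h^2/\beta|_\xi=1$. Since $\xi$ has the same residue field as $K$, we may even assume $|h^2/\beta-1|_\xi<1$. One of the square roots $\gamma\in\overline F$ of $\beta$ then satisfies $|h-\gamma|_\xi<|\gamma|$. Any $\sigma\in\Gal(\overline F/F')$ fixes both $h$ and $\xi$, hence we also have $|h-\sigma\gamma|_\xi<|\gamma|$. Since $|2|=1$, this rules out $\sigma\gamma=-\gamma$. Thus $\gamma\in F'$ and $A(h)\in\Lambda'$.

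It follows that $\Lambda_0\subset\Z_{(2)}\Lambda'$. Given three elements of $\Lambda$, a unimodular transformation brings two of them into $\Lambda_0$. By (\ref{ostr}), we get
\begin{equation}\label{det}
n\det(A_1,A_2,A_3)\in\Z_{(2)}\qquad\hbox{for all }A_1,A_2,A_3\in\Lambda.
\end{equation}

{\em The classes of $A(x)$ and $A(y)$ in $\Lambda/2\Lambda$ are linearly dependent.} If not, Lemma \ref{split}, applied at the nonsplit point $\tau(\xi)$, shows that $0$, $A(a)$, and $A(b)$ are distinct in $\Lambda/2\Lambda$. For $s,t,u\in L$, the nonzero terms among $s^2$, $at^2$, and $bu^2$ then have distinct absolute values at $\xi$. This is impossible, since the conic has a point over $F(C)\subset L$.

One of $A(x)$, $A(y)$, or $A(x)+A(y)$ is therefore in $2\Lambda$, so that $\rho(e)$ is twice the determinant of three elements of $\Lambda$. We conclude with (\ref{det}).
\end{proof}

\section{The threefolds $X_c$}

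\subsection{Models with $b_3=0$}\label{models}
Let $a,b\in\C(x,y)^*$ and let $S$ be an iterated blow-up of $\P^1\times\P^1$. The {\em odd locus} $D\subset S$ is the union of the curves along which $a$ or $b$ has odd order. The residue of $(a,b)$ along a smooth component $E$ of $D$ is the class in $\C(E)^*/\C(E)^{*2}$ of $a^{\ord_E(b)}b^{-\ord_E(a)}$. The points where it has odd order, which we call its {\em branch points,} are even in number and lie on other components of $D$.

\begin{lemm}\label{b3}
Assume that $D$ has simple normal crossings, that its components are rational, and that each residue has at most two branch points. Then $(a,b)$ has a model $X$ with $b_3(X)=0$.
\end{lemm}

\begin{proof}
Write $D=D_0+D_1+D_2$, according to whether $a$ and $b$, or only $a$, or only $b$, have odd order, and let $f_i$ be an equation of $D_i$. Our conic is the generic fiber of a hypersurface
$$f_0T_0^2=f_1T_1^2+f_2T_2^2$$
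in the projectivization of a sum of three line bundles on $S$. This hypersurface is smooth, except for one node over each singular point of each $D_i$. Let $X$ be the blow-up of these nodes.

We compute the Hodge--Deligne polynomial of $X$ by stratifying $S$. Over $S\smallsetminus D$, we have a smooth conic bundle, whose polynomial is that of $(S\smallsetminus D)\times\P^1$. Over a component $E^0$ of the smooth locus of $D$, we have the disjoint union of a copy of $E^0$ and of an $\A^1$-bundle over the double cover of $E^0$ defined by the residue; the components of this cover are rational. What remains consists of conics and quadric surfaces. All these strata contribute polynomials in the class of $\A^1$. Hence $h^{p,q}(X)=0$ for $p\ne q$.
\end{proof}

The torsion subgroup of $H^3(X,\Z)$ is the Brauer group of $X$. When $a=y$, it embeds into the Brauer group of the generic fiber of $y:X\to\P^1$, which we compute with the following classical fact (\cite{cs}, \S11.3). Let $a$ be a nonsquare in a field $k$ and let $f\in k[x]$ be a separable polynomial whose irreducible factors have odd degrees. {\em The Brauer group of a smooth projective model of the surface $s^2-at^2=f(x)$ is generated by $\Br(k)$ and the classes $(a,f')$, where $f'$ is a divisor of $f$, of even degree if $f$ has even degree.} For us, $k=\C(y)$ and $\Br(k)=0$.

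Note also that a model of $(y,b)$ is unirational, since the conic acquires a point over $\C(x,\sqrt y)$.

\subsection{The cohomology of $X_c$}
For $c\in\C^m$, we let $f_c(x,y)$ be the right-hand side of (\ref{eqx}) and we set
$$R_c(y)=\frac{y^{m+1}+c_my^m+\dots+c_1y}{y^{m+1}+1}.$$
We have $R_c(0)=0$ and $R_c(\infty)=1$.

\begin{prop}\label{hx}
For every $c\in\C^m$, the pair $(y,f_c)$ has a model $X_c$, defined over $\overline{\Q(c)}$, such that $H^3(X_c,\Z)=0$.
\end{prop}

\begin{proof}
On any iterated blow-up of $\P^1\times\P^1$, the odd locus consists of components of fibers of $y$ and of the four sections $x=0$, $x=1$, $x=\infty$, and $x=R_c(y)$. The first three are disjoint, the fibers have normal crossings, and sections meet fibers at smooth points. Therefore, at most three branches of the odd locus pass through any given point. It follows that the residue along any exceptional curve has at most three, hence at most two, branch points.

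The residue is $y$ along each of the four sections, $x-1$ along $y=0$, and $x$ along $y=\infty$. It is trivial along the other fibers. Once we blow up to obtain normal crossings, Lemma \ref{b3} gives a model $X_c$ with $b_3(X_c)=0$. The construction can be carried out over $\overline{\Q(c)}$.

Since $(y,f_c)$ vanishes on $X_c$, the only possible nonzero elements of $\Br(X_c)$ are $(y,x)$, $(y,x(x-1))$, and $(y,x-1)$. The valuation of $\C(x,y)$ along $y=0$ has an unramified extension to $\C(X_c)$ whose residue field is purely transcendental over $\C(\sqrt{x-1})$. Neither $x$ nor $x(x-1)$ is a square in that field, so the first two classes are ramified. Similarly, the valuation along $y=\infty$ has an unramified extension whose residue field is purely transcendental over $\C(\sqrt x)$, and $(y,x-1)$ is ramified there. Hence $\Br(X_c)=0$.
\end{proof}

\subsection{The motive $N(X)$}\label{mot}
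We recall a construction from \cite{o}, Propositions 2.1 and 3.1. Let $X$ be a smooth projective rationally connected complex threefold with $H^3(X,\Z)=0$. Its cohomology is torsion-free, and it is algebraic by \cite{v2}. Choose a point $p$, divisors $D_i$ that form a basis of $H^2(X,\Z)$, and 1-cycles $C_i$ that form the dual basis. The correspondence
$$e_X=\Delta_X-X\times p-p\times X-\sum_i(D_i\times C_i+C_i\times D_i)$$
is a symmetric projector, and its class in $H^6(X\times X,\Z)$ is 0. It defines a Chow motive $N(X)$, with integral coefficients and zero cohomology, whose complement in the motive of $X$ is a sum of Lefschetz motives. The image of $e_X$ on $\CH_0(X_F)$ is $A_0(X_F)$. The next lemma is a variant of \cite{v3}, Proposition 2.1.

\begin{lemm}\label{lef}
We have $N(X)=0$ if and only if $X$ has a Chow decomposition of the diagonal.
\end{lemm}

\begin{proof}
The relation $e_X=0$ is such a decomposition. Conversely, assume $\Delta_X=X\times p+Z\circ j^*$, where $j:T\to X$ is a morphism from a smooth projective, possibly disconnected, surface, and $Z\in\CH^2(T\times X)$. Since $e_X\circ(X\times p)=0$ and $e_X$ is symmetric, we get
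$$e_X=j_*\circ({}^tZ\circ e_X\circ Z)\circ j^*.$$
The middle term is a homologically trivial divisor class on $T\times T$, so it is algebraically trivial. The projector $e_X$ is then algebraically trivial, hence nilpotent (\cite{voe}, \cite{v1}), hence 0.
\end{proof}

\subsection{The polygon associated with $c$}

\begin{prop}\label{poly}
Let $K\subset\C$ be a subfield that contains the $c_i$, with an admissible absolute value for which $|c_i|>1$ for some $i$. There is a generic point $r$ such that $A_0((X_c)_{H_r})$ surjects onto $\Z/2\Z$.
\end{prop}

\begin{proof}
Set $c_{m+1}=1$ and consider the continuous piecewise affine function
$$\psi(u)=\max_{1\le i\le m+1}(\lambda(c_i)+iu)-\max(0,(m+1)u).$$
At a generic point $r$, we have $\lambda(R_c(y))=\psi(r_2)$. The first coordinate of the exponent of $f_c$ at $r$ is therefore 1, plus 1 if $r_1>0$, plus 1 if $r_1>\psi(r_2)$.

We have $\psi(0)>0$, whereas $\psi(u)\le0$ for $|u|$ large. The connected component of 0 in the set where $\psi>0$ is thus a bounded interval, and its ends $u_-$ and $u_+$ are in $\Gamma$. Set
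$$P=\{r\in\R^2\mid u_-\le r_2\le u_+,\ 0\le r_1\le\psi(r_2)\}.$$
In the interior of $P$, the above coordinate is 2, so generic points are split (Lemma \ref{split}). The two corners $(0,u_\pm)$ are in $\Gamma^2$. Near any other point of $\partial P$, a point outside of $P$ satisfies $r_1<0<\psi(r_2)$ or $r_1>\psi(r_2)>0$, and the coordinate is 1 or 3. Hence $P$ is isolated and Theorem \ref{crit} applies.
\end{proof}

\section{Recovering the field of the parameters}

\subsection{Constant varieties}
The following lemma is a form of Suslin's rigidity theorem.

\begin{lemm}\label{rig}
Let $Y$ be a smooth connected projective variety over an algebraically closed field $k$, and let $y_0\in Y(k)$. Let $F\supset k$ be a complete valued field with algebraically closed residue field, whose absolute value is trivial on $k$. Then $\CH_0(Y_F)/2$ is generated by the class of $y_0$.
\end{lemm}

\begin{proof}
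Finite extensions of $F$ have the same properties as $F$. By push-forward, it is enough to prove $[p]=[y_0]$ in $\CH_0(Y_F)/2$ for all $p\in Y(F)$.

The functor $U\mapsto\CH^{\dim Y}(U\times Y)/2$ is a homotopy invariant presheaf with transfers on smooth $k$-schemes, and it is killed by 2. By \cite{mvw}, Theorem 7.20, the associated \'etale sheaf is constant. The section $\Delta_Y-Y\times y_0$ over $Y$ vanishes at $y_0$, so it vanishes on some \'etale cover $U\to Y$. Since $Y$ is proper, $p$ extends to the valuation ring of $F$. This ring is strictly henselian, hence $p$ lifts to $U$. Pulling back the section, we obtain $[p]-[y_0]=0$.
\end{proof}

\subsection{The main theorem}

\begin{theo}\label{main}
Let $c\in\C^m$ and let $Y$ be a smooth connected projective variety over an algebraically closed subfield $k$ of $\C$. Assume that one of the following holds:
\begin{itemize}
\item[\rm a)] $X_c$ is stably birational to $Y_\C$;
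\item[\rm b)] $N(X_c)$ is a direct summand of the Chow motive of $Y_\C$.
\end{itemize}
Then $c\in k^m$.
\end{theo}

\begin{proof}
We may assume that $k$ is countable. Choose a countable algebraically closed field $K\subset\C$ that contains $k$ and the $c_i$, over which the birational map in a), or the correspondences in b) and the relations between them, are defined.

Suppose $c_i\notin k$. Then $c_i$ is transcendental over $k$, so $K$ has an absolute value which is trivial on $k$ and satisfies $|c_i|>1$. It is admissible. By Proposition \ref{poly}, there is a field $F=H_r$ such that $A_0((X_c)_F)/2\ne0$. By Lemma \ref{rig}, $\CH_0(Y_F)/2$ is generated by $y_0$.

In case a), this is a contradiction, since $A_0(Y_F)/2=0$. In case b), a correspondence defined over $K$ maps $\CH_0(Y_F)$ onto $A_0((X_c)_F)$. The image of $y_0$ comes from $A_0((X_c)_K)$, which vanishes because $X_c$ is rationally connected. We again obtain $A_0((X_c)_F)/2=0$.
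\end{proof}

\begin{coro}\label{count}
If $X_c$ and $X_{c'}$ are stably birational, or if $N(X_c)$ and $N(X_{c'})$ are isomorphic, then $\overline{\Q(c)}=\overline{\Q(c')}$. For any given $c\in\C^m$, this happens for at most countably many $c'$.
\end{coro}

\begin{proof}
Apply the theorem with $Y=X_{c'}$, then exchange $c$ and $c'$.
\end{proof}

\begin{rema}
By spreading out the construction of Proposition \ref{hx} from a geometric generic point of $\A^m$, we obtain a smooth projective family over an irreducible base, generically finite over $\A^m$, whose fibers are models of the pairs $(y,f_c)$ with $H^3=0$. The variation in Corollary \ref{count} thus takes place inside a single deformation class.
\end{rema}

\subsection{Algebraic parameters}

\begin{coro}\label{arith}
If some $c_i$ is not integral over $\Z[\frac12]$, the threefold $X_c$ has no Chow decomposition of the diagonal, hence is not stably rational. For $m=1$, the threefolds $X_{1/p}$, where $p$ runs through the odd primes, lie in infinitely many stable birational classes.
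\end{coro}

\begin{proof}
The field $\overline{\Q(c)}$ has an admissible absolute value with $|c_i|>1$: take it trivial on $\Q$ if $c_i$ is transcendental, and $p$-adic for a suitable odd prime $p$ otherwise. The first assertion then follows from Proposition \ref{poly}.

For the second one, we may work over $\overline\Q$. Let $Y$ be a smooth projective rationally connected variety over $\overline\Q$. At all places above almost all primes $p$, it has smooth separably rationally connected reduction (\cite{k}, IV.3.11). Fix such a place, let $F'$ be a finite extension of some $H_r$, and let $z\in Y(F')$. Choose $y_0\in Y(\overline\Q)$ with a different reduction. The two reductions lie on a very free rational curve (\cite{k}, IV.3.9), at which the two-point evaluation map is smooth. By Hensel's lemma, $z$ and $y_0$ are joined by a rational curve over $F'$. Hence $A_0(Y_{H_r})=0$ for all generic $r$. By Proposition \ref{poly}, $Y$ is stably birational to $X_{1/p}$ for only finitely many $p$.
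\end{proof}

\section{A family with stably rational fibers}\label{fam}

Let $B\subset\A^2$ be the open set of pairs $(c,d)$ such that $cd(c-1)\ne0$ and the polynomial $x^3(x-c)^2-d(x-1)^2$ has simple roots. It meets the line $c=9$. We set
$$f_{c,d}=\bigl(x^2(x-c)-y(x-1)\bigr)(dx-y^2).$$

\begin{theo}\label{defo}
There is a smooth projective family over $B$ whose fiber $Y_{c,d}$ is a model of $(y,f_{c,d})$, with the following properties.
\begin{itemize}
\item[\rm a)] All fibers satisfy $H^3(Y_{c,d},\Z)=0$.
\item[\rm b)] The fibers $Y_{9,d}$ are stably rational, and their integral Chow motives are sums of Lefschetz motives.
\item[\rm c)] If $c$ and $d$ are algebraically independent over $\Q$, the fiber $Y_{c,d}$ has no Chow decomposition of the diagonal.
\end{itemize}
\end{theo}

\begin{proof}
The odd locus in $\P^1\times\P^1$ consists of the lines $y=0$ and $y=\infty$ and of the smooth rational curves
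$$C_1:\ y=\frac{x^2(x-c)}{x-1}\qquad\hbox{and}\qquad C_2:\ dx=y^2.$$
At $(0,0)$ and $(\infty,\infty)$, the curve $C_1$ is simply tangent to the line and $C_2$ is transverse to both. By the definition of $B$, all other singular points of the odd locus are nodes.

Let $S$ be obtained by blowing up these two points, then the two infinitely near points in the directions of the lines. This surface does not depend on $(c,d)$, and the total transform of our four curves is a relative simple normal crossing divisor in $S\times B$. The construction of Lemma \ref{b3} can therefore be made over $B$, and it gives a smooth projective family.

The residue is $y$ along $C_1$ and $C_2$, it is $x(x-c)$ along $y=0$, and it is $x-1$ along $y=\infty$. Each has two branch points. Each exceptional curve meets the other curves in at most three points. Hence $b_3(Y_{c,d})=0$. Over $\C(y)$, the polynomial $f_{c,d}$ is the product of an irreducible cubic and a linear factor, so $\Br(Y_{c,d})=0$ by \S\ref{models}. This proves a).

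For $c=9$, the cubic factor $x^3-9x^2-yx+y$ has discriminant $4y(y+27)^2$. After the substitution $x=y^2/d+1/x'$, our equation takes the form $s^2-yt^2=f(x')$, where $f$ is an irreducible cubic over $\C(y)$ whose discriminant is $y$ times a square. Such a surface is stably rational over its ground field, by the theorem of Beauville, Colliot-Th\'el\`ene, Sansuc, and Swinnerton-Dyer (\cite{bcss}, th.~1). Together with Lemma \ref{lef}, this proves b).

For c), endow $\overline{\Q(c,d)}$ with an absolute value, trivial on $\Q$, such that $\lambda(c)=2$ and $\lambda(d)=5$. Let $P$ be the triangle
$$r_1\ge0,\qquad r_2\ge r_1+2,\qquad 2r_2\le r_1+5.$$
Its vertices $(0,2)$, $(0,\frac52)$, and $(1,3)$ are in $\Gamma^2$. In its interior, the dominant terms of the two factors of $f_{c,d}$ are, up to sign, $xy$ and $dx$. Just outside of its three sides, taken in the above order, they are $y$ and $dx$, then $cx^2$ and $dx$, then $xy$ and $y^2$. The exponent of $x$ is thus 2 inside, and 1, 3, and 1 outside. By Lemma \ref{split}, $P$ is isolated and contains split points, and Theorem \ref{crit} applies.
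\end{proof}

\section{Sarkisov's threefolds}\label{sark}

\subsection{The threefolds $X(\Delta,\eta)$}
Let $\Delta\subset\P^2$ be an irreducible nodal curve of degree $d$ whose normalization $E$ has genus 1, and let $\eta\in H^1(E,\Z/2\Z)$ be nonzero. There is a unique class $\alpha\in\Br(\C(\P^2))$ whose only nonzero residue on $\P^2$ is $\eta$ along $\Delta$, and it is the class of a conic (\cite{am}). The associated standard conic bundle $X(\Delta,\eta)$, over the blow-up of the nodes of $\Delta$, satisfies $H^3=0$. It is irrational for $d\ge12$ (\cite{sa}) and rational for $d\le5$; we refer to \cite{p} for these facts.

\begin{theo}\label{tsark}
For $d\ge6$ and $(\Delta,\eta)$ very general, $X(\Delta,\eta)$ has no Chow decomposition of the diagonal. In particular, it is not stably rational.
\end{theo}

A general pair $(\Delta,\eta)$ is given by $(E,\eta)$, three linearly equivalent divisors $D_i=p_{i1}+\dots+p_{id}$ on $E$, for $i\in\{0,1,2\}$, and functions $x$ and $y$ with divisors $D_1-D_0$ and $D_2-D_0$. These data form an irreducible family defined over $\Q$.

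Let $K$ be the completion of the field of complex Puiseux series. It is admissible, with $\Gamma=\Q$, and it is abstractly isomorphic to $\C$. It is therefore enough to prove the theorem for one $K$-point of this family which is generic over $\Q$.

\subsection{The loop $\gamma$}
Let $\gamma:\R/16\Z\to\R^2$ be the closed polygonal path, parametrized by arc length, with successive corners
$$(0,0),\ (3,0),\ (3,2),\ (1,2),\ (1,1),\ (2,1),\ (2,3),\ (0,3).$$
Set $e_0=(-1,-1)$, $e_1=(1,0)$, and $e_2=(0,1)$. At the first four corners, the derivative of $\gamma$ jumps by
$$e_1+e_2,\qquad e_0+2e_2,\qquad e_0,\qquad e_0+2e_1,$$
and this pattern is repeated at the last four. Each $e_i$ occurs 6 times. By adding $(d-6)(e_0+e_1+e_2)=0$ to one of the jumps, we obtain integers $t_{ij}$, for $0\le i\le2$ and $1\le j\le d$, such that
$$\gamma''=\sum_{i,j}e_i\,\delta_{t_{ij}}.$$
Since $\gamma$ is periodic with integral slopes, the sum $\sum_jt_{ij}$ is independent of $i$ modulo 16.

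Let $E=K^*/q^\Z$ be a Tate curve with $\lambda(q)=-16$. Its skeleton is the circle $\R/16\Z$, and $E(K)$ retracts to it by the homomorphism induced by $\lambda$. Choose points $p_{ij}$ that retract to $t_{ij}$. We choose them freely, except for $p_{1d}$ and $p_{2d}$, which we determine by the linear equivalence of the $D_i$; by the last remark, these two points retract to the right place.

Let $x$ and $y$ be functions with divisors $D_1-D_0$ and $D_2-D_0$. By the properties recalled in \S\ref{flow}, the restriction of $(\lambda(x),\lambda(y))$ to the circle has the same second derivative as $\gamma$. After rescaling $x$ and $y$, {\em it is equal to $\gamma$.} There are uncountably many choices for $q$, for each free point, and for each scaling factor. Choosing them in turn transcendental over the field of definition of the previous data, we obtain a point which is generic over $\Q$.

We take for $\eta$ the class of the double cover $K^*/q^{\Z/2}\to E$ given by squaring. It is obtained locally by extracting a square root of the coordinate on $K^*$. It therefore splits at all points of $E^{\rm an}$ off the circle, and it does not split at the points of the circle with irrational parameter.

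\subsection{The split locus}

\begin{lemm}\label{cross}
A generic point $r$ is split if and only if the half-line $\{(u,r_2)\mid u<r_1\}$ meets $\gamma$ an even number of times.
\end{lemm}

\begin{proof}
Let $H\subset H_r$ be the completion of $K(y)$. Its residue field is $\C$ and its value group is $\Q\oplus\Z r_2$. Its finite extensions are the fields $H(y^{1/n})$, so that $\Br(H)=0$.

The image of $\alpha$ in $\Br(H(x))$ is unramified on $\A^1_H$, except possibly at the closed points of $\Delta_H$. These correspond to the points of $E^{\rm an}$ where $\lambda(y)=r_2$, and the residue is nonzero exactly at those which lie on the circle. At such a point, $\lambda(y)$ has slope $\pm1$, so the completed residue field is $H$ itself and the residue is the class of $y$. Let $\theta_1,\dots,\theta_n\in H$ be the corresponding values of $x$. The points $(\lambda(\theta_i),r_2)$ are the points of $\gamma$ at height $r_2$.

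Since $\Br(\A^1_H)=0$, a class in $\Br(H(x))$ is determined by its residues on $\A^1_H$, hence
$$\alpha=\sum_{i=1}^n(y,x-\theta_i).$$
Over $H_r$, the $i$th term is $(y,x)$ if $\lambda(\theta_i)<r_1$. Otherwise, it is $(y,-\theta_i)$, which comes from $\Br(H)$ and is 0. Since $(y,x)\ne0$ by Lemma \ref{split}, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tsark}]
The vertical sides of $\gamma$ are
$$\{0\}\times[0,3],\qquad\{1\}\times[1,2],\qquad\{2\}\times[1,3],\qquad\{3\}\times[0,2].$$
Let $P$ be the square $[1,2]^2$. The number of intersections in Lemma \ref{cross} is 2 in the interior of $P$. It is 3 in the unit square to the right of $P$, and it is 1 in the unit squares to its left, above it, and below it. The corners of $P$ are in $\Gamma^2$. Hence $P$ is isolated and contains split points. We conclude by applying Theorem \ref{crit} to a model of $\alpha$, which is birational to $X(\Delta,\eta)$.
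\end{proof}

\end{document}
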